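# On asymptotic stability of ground states of NLS with a generic periodic potential in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $iu_t-h_0u+\beta(|u|^2)u=0$ on the line, where $h_0=-\frac{d^2}{dx^2}+P(x)$ and $P$ is smooth and periodic. Cuccagna and Visciglia proved asymptotic stability of ground states when $h_0$ has finitely many bands, assuming spectral conditions on the linearization and a Fermi golden rule. We treat a Baire generic pair $(P,\beta)$, for which there are infinitely many bands, and we assume none of these conditions. The family of ground states attracts nearby solutions in $L^p$ for $p>2$, and the radiation scatters in $H^1$ on compact energy intervals without band edges. The main step shows that the generic equation has no breathers, of any size.

## §1 Introduction

Let $h_0=-\frac{d^2}{dx^2}+P(x)$ with $P\in\mathcal P:=C^\infty(\mathbb R/\mathbb Z,\mathbb R)$, and consider
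$$iu_t-h_0u+\beta(|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R. \tag{1.1}$$
Cuccagna and Visciglia [CV] proved asymptotic stability of the standing waves $e^{i\omega t}\phi_\omega$ under nine hypotheses. We keep four of them, with the same labels.

**(H2)** $\beta$ lies in $\mathcal B:=\{\beta\in C^\infty([0,\infty),\mathbb R):\beta(0)=\beta'(0)=\beta''(0)=0\}$.

**(H4)** For $\omega$ in an open interval $\mathcal O\subset(-\inf\sigma(h_0),\infty)$, the equation $h_0\phi+\omega\phi=\beta(\phi^2)\phi$ has a $C^1$ family of positive solutions $\phi_\omega\in H^1$.

**(H5)** $\frac{d}{d\omega}\|\phi_\omega\|_{L^2}^2>0$ on $\mathcal O$.

**(H6)** $L_+=h_0+\omega-\beta(\phi_\omega^2)-2\phi_\omega^2\beta'(\phi_\omega^2)$ has trivial kernel and Morse index one.

We drop the other five: the finite band condition (H1), the growth condition (H3), the conditions (H7) on eigenvalues and resonances of the linearization, the nonresonance conditions (H8), and the Fermi golden rule (H9). We give $\mathcal P\times\mathcal B$ the Fréchet topology of locally uniform convergence of all derivatives.

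**Theorem 1.1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal P\times\mathcal B$ with the following property. Let $(P,\beta)\in\mathcal G$, assume (H4)–(H6), and fix $\omega_0\in\mathcal O$. There are $\epsilon_0,C>0$ such that, if $\inf_\gamma\|u(0)-e^{i\gamma}\phi_{\omega_0}\|_{H^1}<\epsilon<\epsilon_0$, then*
$$u(t)=e^{i\theta(t)}\phi_{\omega(t)}+e^{-ith_0}u_++\tilde r(t),\qquad |\omega(t)-\omega_0|+\|u_+\|_{H^1}\le C\epsilon,$$
*with $\theta,\omega\in C^1$, and as $t\to+\infty$:*

1. *$\|\tilde r(t)\|_{L^p}\to0$ for $2<p\le\infty$, and $|\dot\omega|+|\dot\theta-\omega|\to0$;*
2. *$\|g(h_0)\tilde r(t)\|_{H^1}\to0$ for every $g\in C_c(\mathbb R)$ that vanishes at the band edges of $h_0$.*

All gaps of $h_0$ are open for the pairs in $\mathcal G$. This is the case left open in [CV], on the ground that the linearization can then have infinitely many eigenvalues. Theorem 1.1 allows such eigenvalues, as well as embedded eigenvalues and threshold resonances.

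The theorem falls short of the ideal statement in two ways, and it does not contain the theorem of [CV]. First, it is generic: it certifies no prescribed pair $(P,\beta)$. Second, we do not prove that $\omega(t)$ converges or that $\tilde r(t)\to0$ in $H^1$. What is not excluded is a remainder whose amplitude tends to zero and whose spectrum concentrates at the band edges or at infinity.

The pairs that satisfy (H4)–(H6) on some interval form an open set, by the implicit function theorem. This set is not empty. Take $\beta(s)=a(s^3-s^4)$ with $a$ large, and $P=0$. The mass of $\phi_\omega$ diverges at the largest frequency, so (H5) holds somewhere. Passing to $P=-\delta\cos2\pi x$ with $\delta>0$ small moves the translation eigenvalue of $L_+$ to $\frac12\|\phi'\|_{L^2}^{-2}\int P''\phi^2+O(\delta^2)>0$.

Theorem 1.1 follows from two results that do not involve ground states. We call a solution $U\in C(\mathbb R,H^1)$ of (1.1) **trapped** if
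$$\sup_t\|U(t)\|_{H^1}<\infty,\qquad |U(t,x)|\le C\langle x\rangle^{-2/5},\qquad e^{ith_0}U(t)\rightharpoonup0\ \text{ as }t\to\pm\infty .$$

**Theorem 1.2.** *For every $(P,\beta)\in\mathcal P\times\mathcal B$ there is $\epsilon_*>0$ with the following property. Let $u$ be a solution bounded in $H^1$ for $t\ge0$, with $\sup_{t\geq0}\|u(t)\|_{H^1(|x|\ge R_0)}\le\epsilon_*$ for some $R_0$. Then every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t,x)$ converges to a trapped solution, uniformly on $[-T,T]\times\mathbb R$ for every $T$.*

**Theorem 1.3.** *For $(P,\beta)\in\mathcal G$, every trapped solution is a standing wave.*

In particular, for $(P,\beta)\in\mathcal G$ every solution that is almost periodic in $H^1$ is a standing wave.

The usual approach to internal modes is the nonlinear Fermi golden rule [Sg, BP, SW]. It handles finitely many modes when certain coefficients do not vanish [C2], and their nonvanishing has been checked in special models such as [Ma]; see the surveys [CM, Ge]. We know of no earlier asymptotic stability result for (1.1) with infinitely many bands.

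The scheme of compactness followed by a Liouville theorem is that of Martel and Merle [MM]. Theorem 1.2 adapts the incoming/outgoing decomposition of Enss [En], used for nonlinear equations in [T] and, in 1D without periodic potential, in [SS, StS]. Attraction to standing waves for generic equations is conjectured in [KK]. Generic nonexistence of small single-bump Klein–Gordon breathers is proved in [GGSZ] by a different method.

The idea behind Theorem 1.3 is as follows. A narrow bump added to $\beta$ at the level $s_0$ acts as a thin wall carried by the curve $|U|^2=s_0$. A short ripple added to $P$ acts as a grating. A wall that moves across a grating radiates, as in the Smith–Purcell effect [SP]. The ripple also opens new gaps, and we must show that the modes in these gaps are too weak to cancel the emission.

**Notation.** We set $\mathcal N(u)=\beta(|u|^2)u$ and $D=i\partial_t$. The *time spectrum* of a function is its spectrum with respect to $D$, so $e^{-iEt}$ has time spectrum $\{E\}$. We fix an even $\varphi\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$. The $n$-th gap of $h_0$ is $[E_n^-,E_n^+]$; its length is $\gamma_n\ge0$, and $|E_n^\pm-\pi^2n^2|\le\|P\|_\infty$. A function $\vartheta(k)$ of the quasimomentum is identified with the corresponding Bloch multiplier (§6), and $\Pi^\pm=1_{\{\pm k>0\}}$. For functions of $t$ we write
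$$\|f\|_{[\ell]}^2=\sup_{t_0}\ \ell\int_{|t-t_0|\le1/\ell}|f|^2dt .$$

## §2 Modulation and set up

We recall orbital stability and modulation ([W, GSS]; see [CV, §2]). Their proofs do not use the band structure. They do not need (H3) either, since $H^1\subset L^\infty$.

**Theorem 2.1.** *Assume (H4)–(H6), and let $u(0)$ be as in Theorem 1.1 with $\epsilon_0$ small. Then $u$ is global and $u=e^{i\theta}(\phi_\omega+r)$, with $\theta,\omega\in C^1$ and*
$$|\omega-\omega_0|+\|r\|_{H^1}\le C\epsilon,\qquad|\dot\omega|+|\dot\theta-\omega|\le C\|r\|_{L^\infty}^2.$$
*The decomposition is locally unique under the conditions $\operatorname{Re}\langle r,\phi_\omega\rangle=\operatorname{Im}\langle r,\partial_\omega\phi_\omega\rangle=0$.*

**Lemma 2.2.** *Let $U\in C(\mathbb R,H^1)$ be a smooth solution with $\rho=|U|^2$ independent of $t$. Then $U=e^{i\alpha+i\omega t}\phi(x)$ with $\phi$ real. If (H4)–(H6) hold and $U(0)$ is close in $H^1$ to the orbit of $\phi_{\omega_0}$, then $\pm\phi=\phi_\omega$.*

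*Proof.* The current $\operatorname{Im}\bar UU_x$ is independent of $x$ and integrable, so it vanishes. On an interval where $\rho>0$ we therefore have $U=e^{i\theta(t)}\sqrt\rho$, and (1.1) makes $\dot\theta$ a constant $\omega$.

Extend $\sqrt\rho$ from this interval to a real solution $\phi$ of $(h_0-\beta(\rho)+\omega)\phi=0$. Consider the maximal interval on which $U=e^{i\alpha+i\omega t}\phi$. At a finite endpoint we would have $(\phi,\phi')\ne0$, so $\rho>0$ in a punctured neighbourhood. Matching $(U,U_x)$ would then continue the identity past that endpoint. Hence the interval is $\mathbb R$.

In the last claim, $\pm\phi$ is close to $\phi_{\omega_0}$. Testing its equation against $\phi_{\omega_0}$ shows that $\omega$ is close to $\omega_0$. Since $L_+$ is invertible, the implicit function theorem applies. ∎

## §3 Spacetime estimates for $h_0$

The following lemmas hold for every $P\in\mathcal P$. They are proved in §7.

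**Lemma 3.1 (Strichartz estimate).** *For $f\in H^1$ we have $\|e^{-ith_0}f\|_{L^6_tL^\infty_x}\le C\|f\|_{H^1}$, and $\|e^{-ith_0}f\|_{L^\infty}\to0$ as $t\to\infty$.*

**Lemma 3.2 (propagation).** *Let $\vartheta\in C_c^\infty(\mathbb R^\pm\setminus\pi\mathbb Z)$. There is $c>0$ such that the kernel of $e^{-ish_0}\vartheta$ is $O((1+|s|+|x-y|)^{-\infty})$ in the region $\pm s(x-y)\le cs^2$.*

**Lemma 3.3 (exterior bound).** *Let $w\in C([0,T],H^1)$ solve $iw_t-h_0w=F$. Assume $\|w(t)\|_{H^1}+\|F(t)\|_{L^2}\le1$, and $\|F(t)\|_{H^1(|x|\ge R)}\le R^{-12/5}$ for $R\ge2$. Then*
$$|w(t,x)|\le C\langle x\rangle^{-2/5}+\eta(t),\qquad\|\eta\|_{L^6(0,T)}\le C,$$
*with $C$ independent of $T$.*

**Lemma 3.4 (gap lengths).** *Let $w:\mathbb Z\to[1,\infty)$ be even and submultiplicative, and set $\|P\|_w^2=\sum w_j^2|\hat P(j)|^2$. If $\|P\|_\infty+\|P\|_w\le a$, then $\gamma_n\le C(a)/w_n$ for $n\ge n_0(a)$.*

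**Lemma 3.5 (high time frequencies).** *Assume the following.*

- *$\sup_t\|V(t)\|_{H^1}\le1$, and $e^{ith_0}V(t)\rightharpoonup0$ as $t\to\pm\infty$.*
- *$(h_0-D)V=f$, with $\langle x\rangle^2f\in L^\infty$.*
- *The time spectrum of $V$ lies in $\{\ell^2\le|E|\le4\ell^2\}$, with $\ell\ge\ell_0$.*
- *Every gap within distance $3$ of this spectrum has length at most $\gamma$, where $0<\gamma\le1/10$.*

*Then $V=V_1+V_2$, where for every $r\in\mathbb R$*
$$\sup_{|x|\ge r+1}\|V_1(\cdot,x)\|\le C\ell^{-1/4}\sup_{|y|\ge r}\langle y\rangle^2\|f(\cdot,y)\|+Ce^{-\ell/8}\|f\|_\infty,$$
$$\|V_2\|_\infty\le C\gamma^{1/2}\ell^{-1},\qquad\sup_x\|V_2(\cdot,x)\|_{[\ell]}\le C\gamma^{1/2}\ell^{-3/2}.$$
*Here $\|\cdot\|$ is the $L^\infty_t$ norm or any of the norms $\|\cdot\|_{[N]}$. The constants $C$ and $\ell_0$ depend only on a bound for $\|P\|_\infty$.*

## §4 Nonlinear argument for Theorems 1.1 and 1.2

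For $v$ bounded in $H^1$ and $a>0$, write $\mathcal N(v)=F+G$ with $F=\varphi(a^{-2}\langle x\rangle^{4/5}|v|^2)\mathcal N(v)$. Set
$$\eta_a(t)=\sup_x\big(|v(t,x)|-\tfrac a2\langle x\rangle^{-2/5}\big)^+ .$$
On the support of $F$ we have $|v|\le2a\langle x\rangle^{-2/5}$, and on that of $G$ we have $|v|\le2\eta_a$. By (H2),
$$\|F\|_{H^1(|x|\ge R)}\le Ca^6\langle R\rangle^{-12/5}\|v\|_{H^1},\qquad\|G\|_{H^1}\le C\eta_a^6\|v\|_{H^1}, \tag{4.1}$$
where $C$ depends on a bound for $\|v\|_\infty$.

**Lemma 4.1.** *Let $u$ be as in Theorem 1.2, with $\epsilon_*$ small, and take $v=u$.*

1. *For some $a$, we have $\eta_a\in L^6(0,\infty)$ and $\eta_a(t)\to0$.*
2. *The function $e^{ith_0}u(t)$ has a weak limit $u_+$ in $H^1$ as $t\to+\infty$.*
3. *For $\vartheta$ as in Lemma 3.2,*
$$\limsup_{t\to\infty}\|\vartheta(u(t)-e^{-ith_0}u_+)\|_{L^2(|x|\ge R)}\le C_\vartheta R^{-7/5}.$$

*Proof.* (1) We may take $R_0\in\mathbb N$. Put $\tilde u(t,x)=\chi(x)u(t,x+R_0)$, where $\chi$ is smooth, vanishes for $x\le0$, and equals $1$ for $x\ge1$. Then
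$$i\tilde u_t-h_0\tilde u=F_0-\mathcal N(\tilde u),$$
with $F_0$ supported in $[0,1]$ and $\|\tilde u\|_{H^1}+\|F_0\|_{L^2}\le C\epsilon_*$.

Split $\mathcal N(\tilde u)=F+G$ with $a=1$, and let $X(T)$ be the $L^6(0,T)$ norm of the corresponding $\eta_1$. Suppose $X(T)\le1$. By (4.1) and Lemma 3.1, the function $g=i\int_0^te^{-i(t-s)h_0}G\,ds$ has norm at most $C\epsilon_*$ in $L^\infty H^1\cap L^6L^\infty$. Lemma 3.3, applied to $\tilde u-g$, gives
$$|\tilde u|\le C\epsilon_*\langle x\rangle^{-2/5}+\eta(t),\qquad\|\eta\|_{L^6(0,T)}\le C\epsilon_* .$$
For small $\epsilon_*$ this implies $X(T)\le1/2$. By continuity, $X(\infty)\le1$.

The same argument applies for $x\le-R_0$. Hence $\eta_a\in L^6$ for $v=u$ and $a$ large. Since $u_t$ is bounded in $H^{-1}$, interpolation gives $\|u(t)-u(s)\|_\infty\le C|t-s|^{1/4}$. Thus $\eta_a$ is uniformly continuous, and so it tends to zero.

(2) Now split $\mathcal N(u)=F+G$ with this $a$, so that $G\in L^1H^1$. For compactly supported $f$, Lemma 3.2 and (4.1) give $|\langle F(s),e^{-ish_0}\vartheta f\rangle|\le C\langle s\rangle^{-12/5}$. The functions $\vartheta f$ span a dense subspace of $L^2$, so Duhamel's formula gives the weak limit.

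(3) Suppose that $\vartheta$ is supported in $k>0$; the other case is symmetric. For $s,t\ge0$,
$$\|e^{-ish_0}\vartheta F(t)\|_{L^2(x\le-R)}+\|e^{ish_0}\vartheta F(t)\|_{L^2(x\ge R)}\le C(R+s)^{-12/5}.$$
Indeed, Lemma 3.2 handles the part of $F$ in $|y|\le(R+cs)/2$, and (4.1) handles the rest.

Let $v=u-e^{-ith_0}u_+$. On $x\le-R$, use Duhamel's formula from a fixed time $t_1$. The free term tends to zero in $L^2(x\le-R)$ as $t\to\infty$. The other terms are at most $CR^{-7/5}+C\|G\|_{L^1((t_1,\infty),L^2)}$. Then let $t_1\to\infty$.

On $x\ge R$, use Duhamel's formula from a time $t_2\to\infty$. The free term tends weakly to zero by (2), and the other terms are bounded in the same way. ∎

*Proof of Theorem 1.2.* By the Arzelà–Ascoli theorem, a subsequence of $u(t_n+\cdot)$ converges locally uniformly to a solution $U$ that is bounded in $H^1$. By Lemma 4.1(1), the convergence is uniform in $x$ and $|U|\le a\langle x\rangle^{-2/5}$.

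Since $e^{-ith_0}u_+\rightharpoonup0$, Lemma 4.1(3) gives $\sup_t\|\vartheta U(t)\|_{L^2(|x|\ge R)}\le CR^{-7/5}$. Thus $\{\vartheta U(t)\}$ is precompact in $L^2$. The spectrum of $h_0$ is absolutely continuous, so $e^{ith_0}\vartheta U(t)\rightharpoonup0$ as $t\to\pm\infty$. By density the same holds without $\vartheta$. ∎

*Proof of Theorem 1.1, assuming Theorem 1.3.* By Theorem 2.1, Theorem 1.2 applies when $\epsilon_0$ is small. By Theorem 1.3 and Lemma 2.2, every sequence $u(t_n)$ with $t_n\to\infty$ has a subsequence converging uniformly to some $e^{i\alpha}\phi_{\omega'}$. The orthogonality conditions pass to the limit, so uniqueness of the decomposition gives $\|r(t)\|_\infty\to0$. Claim 1 follows from Theorem 2.1, Lemma 3.1 and interpolation with the $L^2$ bound.

The functions $e^{i\theta}\phi_\omega$ stay in a compact set. Hence $u_+$ is also the weak limit of $e^{ith_0}e^{i\theta}r(t)$, and $\|u_+\|_{H^1}\le C\epsilon$.

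Finally, $\vartheta\tilde r(t)\to0$ in $L^2_{loc}$ because $\tilde r(t)\rightharpoonup0$. Lemma 4.1(3) upgrades this to convergence in $L^2$. Claim 2 follows by uniform approximation of $g$, since the $L^2$ and $H^1$ norms are equivalent on bounded energy intervals. ∎

## §5 Radiation from a moving level curve

In this section we prove Theorem 1.3. Throughout, $U$ is trapped and $\rho=|U|^2$. Let $\Delta_\ell$, with $\ell^2\in2^{\mathbb N}$, be Littlewood–Paley multipliers in $D$ supported in $\ell^2\le|E|\le4\ell^2$. Convolution in $t$ with a finite measure preserves the three defining properties of a trapped solution, so Lemma 3.5 applies to such convolutions of $U$.

**Lemma 5.1.** *$U$ is smooth, and all its derivatives are bounded.*

*Proof.* Suppose $U(\cdot,x)$ is bounded in the Hölder–Zygmund space $C^s_*$, uniformly in $x$. This holds for $s=1/4$.

Put $\lambda=\langle x\rangle^{-2/5}$. By (H2), $\mathcal N(U)=\lambda^7\mathcal N_\lambda(U/\lambda)$, where the family $\mathcal N_\lambda$ is bounded in $C^\infty_{loc}$ and $U/\lambda$ is bounded. We use the tame estimate $\|H(v)\|_{C^s_*}\le C(H,\|v\|_\infty)\|v\|_{C^s_*}$, valid for $s>0$ and smooth $H$ with $H(0)=0$ [BCD, Ch. 2]. It gives $|\Delta_\ell\mathcal N(U)|\le C\ell^{-2s}\langle x\rangle^{-12/5}$.

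Lemma 3.4 gives $\gamma_n=O(n^{-\infty})$. Lemma 3.5 then yields $|\Delta_\ell U|\le C\ell^{-2s-1/4}$. So $s$ can be raised by $1/8$ indefinitely. The $x$ derivatives are controlled through (1.1). ∎

Let $x_0\in\mathbb Q$, $s_0\in\mathbb Q_{>0}$ and $\nu\in\mathbb N$. We call $U$ **admissible** for $(x_0,s_0,\nu)$ if the following hold.

**(A1)** $\sup_t\|U(t)\|_{H^1}+\|\langle x\rangle^{2/5}U\|_\infty+\|U\|_{C^{30}}\le\nu$.

**(A2)** $s_0\ge2/\nu$, and $|\rho_x|\ge1/\nu$ wherever $|t|\le1/\nu$ and $|\rho-s_0|\le1/\nu$. For these times the set $\{\rho=s_0\}$ is therefore a finite union of graphs $x=\xi_j(t)$.

**(A3)** $\xi_1(0)=x_0$ and $|\ddot\xi_1(0)|\ge1/\nu$. The speed $v=\dot\xi_1(0)$ is positive, and $\operatorname{dist}(2v/\pi,\mathbb Z)\ge1/\nu$.

**(A4)** For each $j$, either $\xi_j-\xi_1$ is a constant integer $c_j$, or $\operatorname{dist}(\xi_j(0),x_0+\mathbb Z)\ge1/\nu$.

**Lemma 5.2.** *If $\rho_t\not\equiv0$, then a time translate of $U(t)$ or of $\bar U(-t)$ is admissible for some $(x_0,s_0,\nu)$.*

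*Proof.* By Sard's theorem, $\rho$ has a positive regular value that is attained at a point where $\rho_t\neq0$. The level curve through this point is properly embedded in a strip $|x|\le R$. It is not a line $x=\mathrm{const}$, so its curvature is nonzero somewhere.

Near such a point the tangent direction varies. Hence there is a point $(t_1,x_1)$ where the curve is a graph $x=\xi_1(t)$, with $\rho_x\ne0$, $\ddot\xi_1\neq0$ and $2\dot\xi_1/\pi\notin\mathbb Z$. These conditions are open. The regular values of $\rho(t_1,\cdot)$ are open and dense in $(0,\infty)$, so after moving $x_1$ we may assume that the level $s_0$ is rational and regular for $\rho(t_1,\cdot)$.

For $t$ near $t_1$, the level set is then a finite union of graphs. Shrink the time interval, once for each $j$, so that $\xi_j-\xi_1$ is either a constant integer or never an integer. Choose as new time origin a point of this interval where $\xi_1$ is rational. Reverse time if $v<0$, and take $\nu$ large. ∎

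Fix $(x_0,s_0,\nu)$, an integer $K\ge10$, a trigonometric polynomial $P_0$, and a polynomial $\beta_0\in\mathcal B$. Fix even nonnegative functions $p,\zeta\in C_c^\infty(-1,1)$ and $b_0\in C_c^\infty(-\frac1{6\nu},\frac1{6\nu})$, all positive at $0$. Put $b=b_0^{(16K)}$. For a large integer $M$, set
$$N=M^{20},\qquad\delta=N^{-K},\qquad p_M(x)=\cos(2\pi Nx)\sum_{j\in\mathbb Z}p(M(x-x_0-j)),$$
$$P_M=P_0+\delta p_M,\qquad\beta_M(s)=\beta_0(s)+\delta^2b(N(s-s_0)).$$

**Proposition 5.3.** *Let $L=102K$, and let $M$ be large. If $(P,\beta)\in\mathcal P\times\mathcal B$ satisfies*
$$\|P-P_M\|_{C^L}+\|\beta-\beta_M\|_{C^L([0,\nu^2])}<N^{-L},$$
*then (1.1) has no trapped solution admissible for $(x_0,s_0,\nu)$.*

*Proof of Theorem 1.3, assuming Proposition 5.3.* The pairs $(P_0,\beta_0)$ are dense, $K$ is arbitrary, and $(P_M,\beta_M)\to(P_0,\beta_0)$ in $C^{K-1}$. So the set of pairs with no solution admissible for $(x_0,s_0,\nu)$ has dense interior.

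Let $\mathcal G$ be the intersection of these countably many interiors with the set of pairs for which all gaps are open. The latter is a dense $G_\delta$ by [Si]. For $(P,\beta)\in\mathcal G$, Lemma 5.2 gives $\rho_t\equiv0$, and Lemma 2.2 concludes. ∎

*Proof of Proposition 5.3.* Suppose that $U$ is admissible. Constants may depend on the fixed data, but not on $M,P,\beta,U$. Put $\mathcal N_0(u)=\beta_0(|u|^2)u$, and let $d\geq1$ bound its degree as a polynomial in $(u,\bar u)$. Choose $R_0$ so that $\rho<s_0/2$ for $|x|\ge R_0$, and put $R_1=R_0+120K+1$. Set
$$\Lambda=\pi^2N,\qquad\mu^2=\delta N^{-3}M^{-1/2},\qquad\tilde\mu=N^{1/2}\mu .$$
We derive incompatible upper and lower bounds for one integral $\mathcal I$.

*First step: the time spectrum of $U$.* Define
$$A_\lambda=\varphi(D/\lambda),\qquad\Gamma_\lambda=\sum_{j\in\mathbb Z}\varphi((D-j\Lambda)/\lambda),$$
the latter for $\lambda\le\Lambda/4$. Both are convolutions with measures of bounded mass; for $\Gamma_\lambda$ this follows from Poisson summation. Put $U^\sharp=\Gamma_{N^{1/2}}U$. We claim that
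$$|U-U^\sharp|\le C\delta^2\ \text{ everywhere},\qquad|U-U^\sharp|\le C\delta^5\ \text{ for }|x|\ge R_1, \tag{5.1}$$
$$\|(1-A_\lambda)U\|_\infty\le C\tilde\mu,\qquad\sup_x\|(1-A_\lambda)U\|_{[N]}\le C\mu\qquad(\lambda\ge N^{1/2}). \tag{5.2}$$

The Fourier coefficients of $p_M$ are $O(M^{-1}\langle(|n|-N)/M\rangle^{-\infty})$. Hence $\|P\|_w\le C$ for the submultiplicative weight
$$w_n=(1+|n|)^{K+1/40}\big(1+\operatorname{dist}(n,N\mathbb Z)/M\big)^{100K}.$$
By Lemma 3.4, $\gamma_n\le C/w_n$ for $n\geq n_0$.

If $n=iN+j$, then $\pi^2n^2\in\Lambda\mathbb Z+\pi^2j^2$. So a gap at distance at least $N^{1/3}/2$ from $\Lambda\mathbb Z$ has $\operatorname{dist}(n,N\mathbb Z)\ge M^3$, and its length is $O(\delta^{10})$. The same bound holds for $cN^{1/6}\le n\le N/2$. For larger $n$ we use $\gamma_n\le Cn^{-K-1/40}$.

Let $Q_\lambda$ be $\Gamma_\lambda$ or $A_\lambda$, with $N^{1/3}\le\lambda\le N^{1/2}$. Since $\mathcal N_0$ is a polynomial, $(1-Q_{3d\lambda})\mathcal N_0(Q_\lambda U)=0$. Moreover,
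$$|\mathcal N(U)-\mathcal N_0(Q_\lambda U)|\le C\langle x\rangle^{-12/5}\big(|(1-Q_\lambda)U|+\delta^21_{\{|x|\le R_0\}}+N^{-L}\big).$$
Put $Z(\lambda,r)=\sup_{|x|\ge r}\|(1-Q_\lambda)U\|$. Apply Lemma 3.5 to $\Delta_\ell(1-Q_{3d\lambda})U$, and sum over $\ell\ge cN^{1/6}$. This gives
$$Z(3d\lambda,r+1)\le CN^{-1/24}Z(\lambda,r)+C\delta^21_{\{r\le R_0\}}+C\kappa .$$
Here $\kappa$ bounds the sum of the terms $V_2$:

- $\kappa=\delta^5$ for $\Gamma_\lambda$ and the $L^\infty_t$ norm;
- $\kappa=\tilde\mu$ for $A_\lambda$ and the $L^\infty_t$ norm;
- $\kappa=\mu$ for $A_\lambda$ and the norm $\|\cdot\|_{[N]}$.

In the last case we used $\|\cdot\|_{[N]}\le C\|\cdot\|_{[\ell]}$ for $\ell\ge N/2$.

Iterate $120K$ times from $\lambda=N^{1/3}$, starting either from a very negative $r$ or from $r=R_0+1$. Since $1-Q_{\lambda'}=(1-Q_{\lambda'})(1-Q_\lambda)$ for $\lambda'\ge2\lambda$, we obtain (5.1) and (5.2).

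*Second step: a test function.* We work on $|x|\le R_1+1$. Put
$$\mathcal L=D+\partial_x^2+\mathcal V,\qquad\mathcal V=-P+\mathcal N_0'(U^\sharp).$$
The real linear map $\mathcal N_0'$ is a Hessian, so $\mathcal L$ is symmetric for the pairing $\operatorname{Re}\iint f\bar g$.

Let $\xi$ be the Taylor polynomial of $\xi_1$ at $0$ of degree $25$. Then $N|\xi-\xi_1|\le CM^{-6}$ for $|t|\le1/M$. For a constant $\alpha$ with $|\alpha|=1$, set
$$q=(2\pi N\dot\xi)^{1/2},\qquad y=x-\xi(t),\qquad\Phi=-2\pi N\xi+qy+\tfrac12\dot\xi y-\frac{\dot q}{4q}y^2,\qquad\Psi_0=\alpha\,\zeta(Mt)e^{i\Phi}.$$
Direct computation gives $\Phi_t+\Phi_x^2=O(1)$ and $\Phi_{xx}=O(1)$. Hence $\mathcal L\Psi_0=O(M)$.

Also $-\Phi_t=E_*+O(N/M)$, where $E_*=2\pi Nv$. By nonstationary phase,
$$\tilde\Psi_0:=\varphi\big(M^{1/2}(D-E_*)/N\big)\Psi_0$$
differs from $\Psi_0$ by $O(N^{-\infty}\langle t\rangle^{-\infty})$, together with all derivatives.

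On functions with time spectrum in $|E|\ge cN$, the operator $D+\partial_x^2$ has the right inverse
$$\mathcal Rf(x)=\int_{|x'|\le R_1+1}\frac{e^{i\sqrt D|x-x'|}}{2i\sqrt D}f(x')\,dx',$$
where $\sqrt E=i|E|^{1/2}$ for $E<0$. The piece $\sigma$ of its symbol with $|E|\sim\ell^2$ satisfies $|\partial_E^j\sigma|\le C_j\ell^{-1-j}$. By Plancherel and Cauchy–Schwarz, $\|\langle\ell t\rangle^j\check\sigma\|_{L^1}\le C_j\ell^{-1/2}$. So $\mathcal R$ has norm $O(N^{-1/4})$ for
$$|||f|||=\sup\big(1+N^{1/2}(|t|-1/M)^+\big)^{20K}|f(t,x)| .$$

Define
$$\Psi=\tilde\Psi_0-\sum_{j=0}^{20K}\mathcal R(-\mathcal V\mathcal R)^j\mathcal L\tilde\Psi_0 .$$
Every term has time spectrum within $CNM^{-1/2}$ of $\pm E_*+\Lambda\mathbb Z$. By (A3), this set is at distance at least $cN$ from $\Lambda\mathbb Z$, so the definition makes sense. Since $\mathcal L\Psi=(-\mathcal V\mathcal R)^{20K+1}\mathcal L\tilde\Psi_0$, we get
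$$|||\Psi-\Psi_0|||\le CM^{-4},\qquad|||\mathcal L\Psi|||\le C\delta^5,\qquad|||\Psi_x|||\le CN. \tag{5.3}$$
For the last bound, $\partial_t$ commutes with $\mathcal R$ and $\partial_tU^\sharp$ is bounded. Thus $|||\Psi_t|||\le CN$, and the equation bounds $\Psi_{xx}$.

If $U^\sharp$ is replaced by $A_{N^{1/2}}U$ in the definition of $\Psi$, the result has time spectrum in $|E|\le CN$. By (5.1) and (5.2), it differs from $\Psi$ by $O(\tilde\mu)$. Therefore
$$\|(1-A_{N^{5/4}})\Psi\|_\infty\le C\tilde\mu. \tag{5.4}$$

*Third step: the upper bound.* Let $\chi\in C_c^\infty(|x|<R_1+1)$ equal $1$ on $|x|\le R_1$. Write (1.1) as
$$\big[(D-h_0)U^\sharp+\mathcal N_0(U^\sharp)\big]+\mathcal L(U-U^\sharp)+\delta^2b(N(\rho-s_0))U=O(\delta^4),$$
and pair it with $\chi\Psi$.

The bracket has time spectrum within $CN^{1/2}$ of $\Lambda\mathbb Z$, so it contributes zero. In the next term, move $\mathcal L$ onto $\chi\Psi$. By (5.1) and (5.3), this term is $O(N\delta^5)$, because $\chi'$ is supported in $|x|\ge R_1$. Also $\Psi=O(\delta^9)$ for $|t|\ge2/M$, with integrable decay.

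Put $Y=(U,\Psi)$ and $\mathcal F(Y)=b(N(|U|^2-s_0))\operatorname{Re}(U\bar\Psi)$. We conclude that
$$\mathcal I:=\iint\varphi(Mt/2)\,\mathcal F(Y)\,dx\,dt=O(\delta^2). \tag{5.5}$$

*Fourth step: the spatial spectrum of $Y$.* On $|x|\le R_1$, the function $Y$ is bounded and satisfies
$$(D+\partial_x^2)Y=\delta p_MY+\mathcal Q(Y)+O(\delta^2),\qquad\mathcal Q(Y)=P_0Y-(\mathcal N_0(U),\mathcal N_0'(U)\Psi).$$
For $0\le j\le K+1$, put $\lambda_j=4^{-j}N^{3/2}$, $\Xi_j=(3d)^jN^{7/8}$ and $B_j=\varphi(-i\partial_x/\Xi_j)$. Decompose $Y$ as the sum of
$$Y_j^{(0)}=A_{\lambda_j}B_jY,\qquad Y_j^{(1)}=A_{\lambda_j}(1-B_j)Y,\qquad Y_j^{(2)}=(1-A_{\lambda_j})Y .$$
Spatial multipliers are applied to $\chi Y$. Their kernels decay rapidly on the scale $N^{-7/8}$, so the cutoff causes only $O(N^{-\infty})$ errors if we shrink the interval by $1$ at each step.

Put $Y^\flat=A_{N^{5/4}}Y$ and $Z_j=\sup|Y_j^{(1)}|$. By (5.2) and (5.4),
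$$\mathcal Q(Y)=\mathcal Q(Y_j^{(0)})+\mathcal Q'(Y^\flat)Y_j^{(2)}+O(Z_j+\tilde\mu^2).$$
The operator $1-B_{j+1}$ annihilates the first term, and $A_{\lambda_{j+1}}$ annihilates the second. The multiplier
$$W_j=(D+\partial_x^2)^{-1}A_{\lambda_j}(1-B_j)$$
has an $L^1$ kernel of norm $O(N^{-7/4})$, because $\lambda_j\ll\Xi_j^2$. Since $\tilde\mu^2\le\delta N^{-2}$, we obtain
$$Y_{j+1}^{(1)}=\delta W_{j+1}(p_MY)+O\big(N^{-7/4}(Z_j+\delta N^{-2})\big).$$
It follows that $Z_K+Z_{K+1}\le C\delta N^{-7/4}$. From now on $j=K+1$, and we drop this index.

Let $H=-(2\pi N)^{-2}p_MU$. By (A1),
$$(D+\partial_x^2)H=p_MU+O(M/N),\qquad\partial_x^2H=-(2\pi N)^2H+O(M/N).$$
The second identity gives $BH=O(N^{-9/4})$. Also $(1-A_\lambda)H=O(N^{-7/2})$, since $H_t=O(N^{-2})$. Hence $W(p_MU)=H+O(N^{-9/4})$, and
$$|Y^{(1)}|\le C\delta N^{-7/4},\qquad U^{(1)}=-\frac{\delta}{(2\pi N)^2}\,p_MU+O(\delta N^{-9/4}). \tag{5.6}$$

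*Fifth step: the lower bound.* We have $\partial_U^2\mathcal F=O(N^2)$ and $\partial_U\partial_\Psi\mathcal F=O(N)$, and $\mathcal F$ is linear in $\Psi$. By Taylor's formula,
$$\mathcal F(Y)=\mathcal F(Y^{(0)})+\mathcal F'(Y^\flat)Y^{(2)}+\mathcal F'(Y)Y^{(1)}+O\big(N^2(|U^{(2)}|^2+|U^{(0)}-U^\flat|^2+\mu^2)\big).$$
Since $\tilde\mu\ll1/N$, for $|t|\le4/M$ all these terms are supported in
$$\Sigma=\{|t|\le4/M,\ |\rho-s_0|\le C/N\}.$$
By (A2), $\Sigma$ is covered by $O(N/M)$ squares of side $1/N$. We estimate the four contributions to $\mathcal I$.

(a) *The error term.* By (5.2) and (5.6), $U^{(2)}$ and $U^{(0)}-U^\flat$ are $O(\mu)$ in $\|\cdot\|_{[N]}$, uniformly in $x$. So each square contributes $O(\mu^2)$. The total is $O(N\mu^2/M)=O(\delta N^{-2}M^{-3/2})$.

(b) *The term $\mathcal F(Y^{(0)})$.* Put $\rho^{(0)}=|U^{(0)}|^2$. By (A1) and (A2), $|\rho_x^{(0)}|\ge1/(2\nu)$ on $\Sigma$. Each $x$ derivative of $Y^{(0)}$ or of $\rho^{(0)}_x$ costs at most $CN^{7/8}$. Moreover,
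$$b(N(\rho^{(0)}-s_0))=\big((N\rho^{(0)}_x)^{-1}\partial_x\big)^{16K}b_0(N(\rho^{(0)}-s_0)).$$
Integration by parts in $x$ gives $O(N^{-16K/8})=O(\delta^2)$.

(c) *The term $\mathcal F'(Y^\flat)Y^{(2)}$.* Since $\partial_tU^\flat=O(1)$, the $i$-th time derivative of $\varphi(Mt/2)\mathcal F'(Y^\flat)$ is $O(N^{1+5i/4})$. The time spectrum of $Y^{(2)}$ lies in $|E|\ge cN^{3/2}$. So this contribution is $O(N^{-\infty})$.

(d) *The term $\mathcal F'(Y)Y^{(1)}$.* By (5.3) and (5.6), it contributes
$$-\frac{\delta}{2\pi^2N}\Big(\operatorname{Re}\mathcal J+o\big(\tfrac1{MN}\big)\Big),\qquad\mathcal J=\iint b'(N(\rho-s_0))\,p_M\,\rho\,U\bar\Psi_0\,dx\,dt .$$

It remains to evaluate $\mathcal J$. By (A4), only the curves $\xi_j=\xi_1+c_j$ contribute. Near such a curve, put $t=\tau/M$, $x=\xi_j(t)+z/N$ and $\sigma_j=\rho_x(0,x_0+c_j)$. Up to errors $o(1)$,
$$N(\rho-s_0)=\sigma_jz,\qquad p_M=p(v\tau)\cos(2\pi N\xi_1+2\pi z),\qquad\bar\Psi_0=\bar\alpha\,\zeta(\tau)e^{2\pi iN\xi_1-iqc_j-i\theta_j},$$
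where the $\theta_j$ are constants and $\theta_1=c_1=0$.

Expanding the cosine produces the phases $4\pi N\xi_1-qc_j$ and $-qc_j$. By (A3), the $\tau$ derivative of the first has size $N/M$. For $c_j\ne0$, the $\tau$ derivative of the second has size $N^{1/2}/M$, because $\dot q=\pi N\ddot\xi/q$. One integration by parts shows that these terms tend to zero. Only the second phase with $j=1$ survives:
$$MN\mathcal J=\frac{\bar\alpha}2\,s_0U(0,x_0)\int\zeta(\tau)p(v\tau)\,d\tau\int b'(\sigma_1z)e^{-2\pi iz}dz+o(1).$$
The last integral has modulus
$$|\sigma_1|^{-1}|2\pi/\sigma_1|^{16K+1}\int b_0(s)\cos(2\pi s/\sigma_1)\,ds .$$
This is bounded below, since $1/\nu\le|\sigma_1|\le C$ and the cosine is at least $1/2$ on the support of $b_0$. The $\tau$ integral is bounded below because $v\le C$, and $|U(0,x_0)|=s_0^{1/2}$.

Choose $\alpha$ so that the main term is real. Then (a)–(d) give $|\mathcal I|\ge c\,\delta N^{-2}M^{-1}$. For large $M$ this contradicts (5.5). ∎

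## §6 Review on Bloch functions for $h_0$

We use the following standard facts [Ea; RS, §XIII.16]. Let $\Delta(E)$ be half the trace of the monodromy matrix. On a lower bounded range of energies, $|\Delta^{(j)}(E)|\le C\langle E\rangle^{-j/2}$ for $j=1,2$. Each closed gap $[E_n^-,E_n^+]$ contains a zero of $\Delta'$, a Dirichlet eigenvalue and a Neumann eigenvalue on $[0,1]$. The function $\Delta'$ has no other zeros.

For $k\notin\pi\mathbb Z$, the band function $E(k)$ is even, increases for $k>0$, and satisfies $\Delta(E(k))=\cos k$. It is a simple eigenvalue of $h(k)=(-i\partial_x+k)^2+P$ on $L^2(\mathbb R/\mathbb Z)$, and $|E'(k)|\le C\langle k\rangle$. Its normalized eigenfunction $m(x,k)$ is bounded uniformly in $x$ and $k$. The operator $e^{-ish_0}\vartheta$ has kernel
$$\frac1{2\pi}\int\vartheta(k)\,e^{i(k(x-y)-sE(k))}\,m(x,k)\overline{m(y,k)}\,dk. \tag{6.1}$$
Plancherel's theorem and the Cauchy–Schwarz inequality give
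$$\|\vartheta f\|_\infty\le C\|\langle k\rangle^{-1}\vartheta\|_{L^2}\|f\|_{H^1}. \tag{6.2}$$

**Lemma 6.1.** *Let $0<\kappa<1$ and $\operatorname{dist}(k,\pi\mathbb Z)\ge\kappa/2$. Then*
$$|E'(k)|\ge c\kappa,\qquad|E^{(j)}(k)|\le C_j\kappa^{1-j}|E'(k)|,\qquad\big|\partial_k^j\big(m(x,k)\overline{m(y,k)}\big)\big|\le C_j\langle k\rangle^4\kappa^{-j}.$$

*Proof.* The first bound follows from $\Delta'(E)E'=-\sin k$.

Between $E(k)$ and any other eigenvalue of $h(k)$ there is a point where $\Delta'=0$ and $|\Delta|\ge1$. We have $1-|\cos k|\ge c\kappa^2$ and $|\Delta''|\le C\langle k\rangle^{-2}$ near $E(k)$. So Taylor's formula shows that the two eigenvalues differ by at least $c\langle k\rangle\kappa$.

On the circle of half this radius about $E(k)$, the spectral theorem gives $\|(-i\partial_x+k)(h(k)-\lambda)^{-1}\|\le C/\kappa$. Also $h(k+z)-h(k)=2z(-i\partial_x+k)+z^2$. Hence the eigenvalue and its Riesz projection extend analytically to $|z|<c'\kappa$, and the projection stays bounded. Composing it on both sides with $(h(k+z)+C)^{-1}$ bounds its kernel by $C\langle k\rangle^4$. Cauchy's estimates give the third bound.

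The cosine is injective on this disc, so $\Delta(E)=\cos k$ shows that $E$ is univalent there. The second bound is the Koebe–Bieberbach estimate for univalent functions. ∎

**Lemma 6.2.** *Let $\ell^2/2\le E\le8\ell^2$ with $\ell\geq\ell_0$. Let the $n$-th gap be the nearest one to $E$, at distance $d$. Let $T(E,x,y)$ be the transfer matrix of $(h_0-E)f=0$ for the vector $(f,f'/\ell)$. Assume either*

- *$d>0$ and $\gamma_n\le Cd$, or*
- *$(d+\gamma_n)|x-y|\le C\ell$.*

*Then $\|T\|\le C'$ and $\|\partial_ET\|\le C'|x-y|/\ell$.*

*Proof.* The matrix $T$ is bounded on unit intervals. By variation of constants, the second estimate follows from the first.

Let $T^1=T(E,0,1)$, so that $\|\partial_ET^1\|\le C/\ell$. Its off-diagonal entries vanish at the Dirichlet and Neumann eigenvalues in the gap. They are therefore $O(e)$, where $e=(d+\gamma_n)/\ell$. Since $\Delta'$ vanishes in the gap, $|\Delta^2-1|\le Ce^2$. The identity
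$$\tfrac14(T^1_{11}-T^1_{22})^2=\Delta^2-1-T^1_{12}T^1_{21}$$
then gives $\|T^1-\Delta I\|\le Ce$. Thus $\|(T^1)^j\|\le\exp(Ce|j|)$, which settles the second case.

In the first case $E=E(k)$, and $|\sin k|\ge cd/\ell\ge c'e$ because $|E'|\le C\ell$. Hence
$$(T^1)^j=\cos(jk)I+\frac{\sin jk}{\sin k}(T^1-\Delta I)$$
is bounded uniformly in $j$. ∎

## §7 Proof of Lemmas 3.1–3.5

*Proof of Lemma 3.1.* The Main Theorem of [C1] states that, for smooth periodic $P$,
$$\|e^{ith_0}\|_{L^1\to L^\infty}\le C\max\{|t|^{-1/2},|t|^{-1/3}\}.$$
The proof there is written out for the case of open gaps, which is the only case that Theorem 1.1 needs.

For large $c$, the operator $(h_0+c)^{-1}$ is bounded on $L^1$, and $(h_0+c)^{-1/2}$ maps $L^1$ to $L^2$. Hence $\|e^{ith_0}(h_0+c)^{-1}\|_{L^1\to L^\infty}\le C\langle t\rangle^{-1/3}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give the Strichartz estimate. The decay in $L^\infty$ follows by density. ∎

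*Proof of Lemma 3.2.* In the stated region, with $c$ small, $|x-y-sE'(k)|\ge c'(|x-y|+|s|)$ on the support of $\vartheta$. Integrate by parts in (6.1). ∎

*Proof of Lemma 3.3.* By symmetry it suffices to estimate $w$ at $x=R\ge4$. Put $\kappa=R^{-4/5}$. Choose $\vartheta^\pm$ with values in $[0,1]$ such that:

- $\vartheta^\pm=1$ on $\{0<\pm k\le R,\ \operatorname{dist}(k,\pi\mathbb Z)\ge\kappa\}$;
- $\vartheta^\pm$ is supported in $\{0<\pm k\le2R,\ \operatorname{dist}(k,\pi\mathbb Z)\ge\kappa/2\}$;
- $|\partial_k^j\vartheta^\pm|\le C_j\kappa^{-j}$.

By (6.2),
$$\|(\Pi^\pm-\vartheta^\pm)f\|_\infty\le CR^{-2/5}\|f\|_{H^1}. \tag{7.1}$$

We claim that the kernel of $e^{-ish_0}\vartheta^\pm$ is $O((|s|+|x-y|)^{-\infty})$, uniformly in $R$, when
$$\pm s(x-y)\le c\kappa s^2\qquad\text{and}\qquad\lambda:=|x-y|+\kappa|s|\ge R/4. \tag{7.2}$$
Indeed, $|x-y-sE'|\ge c'(|x-y|+|sE'|)$ in this region. By Lemma 6.1, each integration by parts in (6.1) gains a factor $C(\kappa\lambda)^{-1}\le C\lambda^{-1/5}$. The claim follows because $R+|s|+|x-y|\le C\lambda^{9/5}$.

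Now use Duhamel's formula from time $0$ for $\vartheta^-w(t)$, and from time $T$ for $\vartheta^+w(t)$. Split $F$ smoothly into a part supported in $y\le3R/4$ and parts $F_{R'}$ supported in $R'/2\le y\le2R'$, where $R'=R,2R,4R,\dots$.

The first part satisfies (7.2) at all elapsed times, so it contributes $O(R^{-\infty})$. The part $F_{R'}$ satisfies (7.2) for elapsed times $|s|\ge CR'/\kappa$, and these contribute $O(R'^{-\infty})$. For the remaining times, $H^1\subset L^\infty$ gives the bound $CR'^{-12/5}R'/\kappa$. The sum over $R'$ is $O(R^{-3/5})$.

Together with (7.1), this yields
$$w(t,R)=\big(e^{-ith_0}\Pi^-w(0)+e^{-i(t-T)h_0}\Pi^+w(T)\big)(R)+O(R^{-2/5}).$$
The two free waves do not depend on $R$, and Lemma 3.1 applies to them. ∎

*Proof of Lemma 3.4.* This is the reduction of Kappeler–Mityagin and Pöschel [KM, Pö]. We repeat it because our weights are not monotone.

Work in the span of $e_m=e^{i\pi mx}$ with $m\equiv n\pmod2$. Let $Q$ be the projection off $e_{\pm n}$, and take real $\lambda$ with $|\lambda-\pi^2n^2|\le a$. Put $\mathcal T=PQ(\lambda+\partial_x^2)^{-1}Q$, and use the norm $\|f\|^2=\sum w_{(m+n)/2}^2|f_m|^2$.

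We have $\sum_{m\ne\pm n}|\lambda-\pi^2m^2|^{-2}\le Cn^{-2}$. The inequalities of Cauchy–Schwarz and Young, with submultiplicativity, give $\|\mathcal T\|\le Ca/n\le1/2$.

If $\lambda=E_n^\pm$, then $\lambda-\pi^2n^2$ is an eigenvalue of the Hermitian $2\times2$ matrix $(1-Q)(1-\mathcal T)^{-1}P(1-Q)$. Since $P$ is real, its two diagonal entries have a common value $\alpha(\lambda)$, and $|\alpha'|\le Cn^{-2}\le1/2$. Since $\|Pe_{-n}\|=\|P\|_w$, its off-diagonal entries have modulus at most $2a/w_n$. Hence
$$|E_n^\pm-\pi^2n^2-\alpha(E_n^\pm)|\le2a/w_n,$$
and therefore $\gamma_n\le8a/w_n$. ∎

*Proof of Lemma 3.5.* We treat positive and negative time frequencies separately. We use the inequality $\|\check\sigma\|_{L^1}\le C\|\sigma\|_{L^2}^{1/2}\|\sigma'\|_{L^2}^{1/2}$ and the translation invariance of the norms.

*Negative frequencies.* Here $V=(h_0-D)^{-1}f$. For $E\le-\ell^2/2$, the Green function satisfies
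$$|G|\le C\ell^{-1}e^{-\ell|x-y|/2},\qquad|\partial_EG|\le C\ell^{-3}e^{-\ell|x-y|/4}.$$
The corresponding time kernel has $L^1$ norm at most $C\ell^{-1}e^{-\ell|x-y|/4}$. So this part can be included in $V_1$.

*Positive frequencies.* By symmetry, take $x\ge0$. Let $S(E,x,y)$ solve $(h_0-E)S=0$ in $y$, with $S=0$ and $S_y=1$ at $y=x$.

Choose a smooth $a(E)$ supported in $[\ell^2/2,8\ell^2]$. We require $a=1$ near the time spectrum of $V$, and $a=0$ within distance $2$ of the gaps longer than $\gamma$. There are $O(\ell)$ gaps in this range, so we can arrange $|a'|\le C$ and $\|a'\|_{L^2}^2\le C\ell$. Put
$$a_0=a\sum_n\varphi\big((E-E_n^-)/(2\gamma)\big),\qquad a_1=a-a_0,\qquad R=\ell/\gamma .$$
By Lemma 6.2, $|S|\le C/\ell$ and $|\partial_ES|\le C|x-y|/\ell^2$. These bounds hold for all $y$ on the support of $a_1$, and for $|x-y|\le2R$ on the support of $a_0$.

Fix $(t,x)$, and let $\psi(s,y)=\frac1{2\pi}\int a_1S\,e^{-iE(t-s)}dE$. Then $\bar\psi$ is a free solution whose Bloch transform lies in $C_c^\infty(\mathbb R\setminus\pi\mathbb Z)$. We have
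$$i\frac d{ds}\int_x^\infty V\psi\,dy=-\int_x^\infty f\psi\,dy-\check a_1(t-s)V(s,x).$$
By Lemma 3.2, $1_{\{y>x\}}\bar\psi(s)-\Pi^\pm\bar\psi(s)\to0$ in $L^2$ as $s\to\pm\infty$. The weak convergence hypothesis on $V$ therefore gives $\int_x^\infty V\psi\,dy\to0$. Integrating in $s$, we find
$$a_1(D)V(x)=-\int_x^\infty(a_1S)(D,x,y)f(y)\,dy .$$

For $a_0$, apply variation of constants to $\chi_RV$, where $\chi_R(y)=\varphi((y-x)/R)$. Adding the two formulas gives $V=V_1+V_2$, with
$$V_1=-\int_x^\infty\big((a_1+\chi_Ra_0)S\big)(D)f\,dy,\qquad V_2=\int_x^\infty(a_0S)(D)\big(2\chi_R'V_y+\chi_R''V\big)dy .$$

The symbol $\sigma=(a-(1-\chi_R)a_0)S$ in $V_1$ satisfies $\|\sigma\|_{L^2}\le C$ and $\|\sigma'\|_{L^2}\le C\ell^{-1/2}\langle x-y\rangle$. Here we used $\|a_0'\|_{L^2}\le CR^{1/2}$, and the fact that $1-\chi_R$ is supported in $|x-y|\ge R$. Hence $\|\check\sigma\|_{L^1}\le C\ell^{-1/4}\langle x-y\rangle^{1/2}$. This proves the bound on $V_1$, and also the absolute convergence of the integrals above.

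The symbol $a_0S$ in $V_2$ is $O(1/\ell)$, and its derivative is $O(1/(\ell\gamma))$. It is supported on intervals $J_n$ of length $8\gamma$, which are separated by at least $c\ell$. Let $g$ be supported in $|t|\le1/\ell$. Sobolev's inequality on intervals of length $c\ell$ gives
$$\sum_n\sup_{J_n}\big(|\hat g|^2+|\hat g'|^2\big)\le C\ell^{-1}\|g\|_{L^2}^2 .$$
Therefore $\|\langle\gamma t\rangle(a_0S)(D)g\|_{L^2}\le C\gamma^{1/2}\ell^{-3/2}\|g\|_{L^2}$. By duality and the $H^1$ bound on $V$,
$$\|V_2(\cdot,x)\|_{L^2(|t|\le1/\ell)}\le\frac{C\gamma^{1/2}}{\ell^{3/2}R}\int_{x+R}^{x+2R}\big\|\langle\gamma t\rangle^{-1}(|V|+|V_y|)\big\|_{L^2_t}dy\le\frac{C\gamma^{1/2}}{\ell^{3/2}(R\gamma)^{1/2}}=C\gamma^{1/2}\ell^{-2}.$$
The same holds on every translate of this time interval, which is the bound in $\|\cdot\|_{[\ell]}$. Since $V_2$ has time spectrum in $[0,8\ell^2]$, Bernstein's inequality gives the $L^\infty$ bound. ∎
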